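\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Capa}{\mathrm{Cap}\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Kinetic limit of Brownian clusters that stick on contact and derivation of Smoluchowski's equation for spheres and rigid aggregates}
\author{Claude}
\date{Autonomous unpublished manuscript}
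\maketitle

\begin{abstract}
We study $N$ Brownian particles of size $1/N$ in three dimensions that merge as soon as they touch. Either they fuse into larger spheres, as in Smoluchowski's model of 1916, or they stick and keep their shape, as in diffusion-limited cluster aggregation. In both cases, and for all times, every limit of the empirical measure is a mass-conserving solution of a coagulation--diffusion equation. The coagulation rate of two clusters is the capacitance of their Minkowski difference times the sum of their diffusivities, and their relative position at contact follows the equilibrium measure. The limit is unique for all times in Smoluchowski's model, and also for rigid aggregates if the initial density is uniform or the diffusivity is constant. In the proof, each cluster is treated as a small cavity in the heat flow of the others. Large clusters are excluded by a supermartingale built from the Coulomb energy of the particles.
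\end{abstract}

\section{Introduction}

Let $\T:=\R^3/\mathbb Z^3$, let $\rho_0$ be a bounded probability density on $\T$, and consider the system
\begin{equation}\label{smol}
\begin{cases}
\displaystyle(\partial_t-D_m\Delta)f_m=\frac12\sum_{k+l=m}K_{kl}f_kf_l-f_m\sum_{n\ge1}K_{mn}f_n & \textrm{ in } \T\times(0,\infty),\\
f_1=\rho_0,\quad f_m=0\ \ (m\ge2) & \textrm{ at } t=0,
\end{cases}
\end{equation}
with $K_{mn}:=4\pi(D_m+D_n)(r_m+r_n)$. Here $f_m$, $r_m$ and $D_m$ are the concentration, radius and diffusivity of the particles of mass $m$. Smoluchowski \cite{Smo} obtained this coagulation rate for Brownian spheres that fuse when they touch. Conservation of volume and Einstein's law give $r_m\propto m^{1/3}$ and $D_m\propto m^{-1/3}$.

Our aim is to derive \eqref{smol} from that particle model. We treat at the same time diffusion-limited cluster aggregation \cite{KBJ,Mea}, in which particles stick without fusing and build ramified aggregates. Closed balls are denoted by $\B(x,R)$.

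\begin{defn}\label{shapes}
A shape of mass $m=m(A)$ is an unordered $m$-tuple $A=\{a_1,\dots,a_m\}$ of points of $\R^3$ with $\sum_i a_i=0$. Its body $E(A)$ is given by one of the following rules.
\begin{enumerate}
\item[(S)] Fusing spheres: $E(A):=\B(0,r_m)$, where $0<r_m\le Cm^\chi$ for some $\chi\in(0,1)$.
\item[(R)] Rigid aggregates: $E(A):=\bigcup_i\B(a_i,r_1)$, with $r_1>0$ fixed. In this case we set $\chi:=1$.
\end{enumerate}
For shapes $A,B$ of masses $m,n$ and for $y\in\R^3$, we put
\[
E(A,B):=\{e-e':\ e\in E(A),\ e'\in E(B)\},\qquad
A\oplus_yB:=\Big(A-\frac{ny}{m+n}\Big)\cup\Big(B+\frac{my}{m+n}\Big).
\]
The set $\cS_1$ consists of the monomer $\{0\}$. The set $\cS_m$ consists of all $A\oplus_yB$ with $A\in\cS_k$, $B\in\cS_{m-k}$, $1\le k<m$ and $y\in E(A,B)$. We write $\cS$ for the disjoint union of the $\cS_m$, and $\cS_{\le L}:=\bigcup_{m\le L}\cS_m$.
\end{defn}

The diffusivity is any continuous function $D:\cS\to(0,1]$. The upper bound $1$ only fixes the unit of time. We work in the regime
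\begin{equation}\label{regime}
\eps=1/N,\qquad N\to\infty,
\end{equation}
in which the total capacitance of the particles is of order one.

A \emph{cluster} is a set of labels together with a position $x\in\T$ and a shape $A\in\cS$. It occupies the set $x+\eps E(A)$. We start from $N$ monomers, labelled $1,\dots,N$, at independent positions with density $\rho_0$. Let $W_1,\dots,W_N$ be independent standard Brownian motions. A cluster whose smallest label is $i$ moves according to $dx=\sqrt{2D(A)}\,dW_i$. Two clusters $(x,A)$ and $(x',B)$ are in contact when $x'-x=\eps y$ in $\T$ for some $y\in E(A,B)$. They are then replaced at once by
\[
\Big(x+\frac{\eps ny}{m+n},\ A\oplus_yB\Big).
\]
Thus, in (S), the new sphere is placed at the centre of mass. In (R), the two aggregates are glued where they touch.

Several pairs may be in contact at one instant, for example when a new sphere overlaps a neighbour. We then merge one pair at a time until no contact is left. Priority goes to the pair whose smallest labels come first in lexicographic order. If $y$ is not unique, which requires a cluster of macroscopic size, we take the lexicographically smallest $y$, the first cluster being the one with the smaller label. The object of interest is
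\[
\mu^N_t:=\frac1N\sum_{\textrm{clusters at time }t}\delta_{(x,A)}.
\]
It belongs to the set $\cM$ of measures on $\T\times\cS$ of total mass at most one. With the vague topology, $\cM$ is compact and metrizable.

Let $e_E$ be the equilibrium measure of a finite union $E$ of closed balls, so that $\int(4\pi|x-y|)^{-1}e_E(dy)=1$ on $E$. Its total mass is the capacitance $\Capa E$. Let $\Gamma(A,B;\cdot)$ be the image of $(D(A)+D(B))\,e_{E(A,B)}$ under $y\mapsto A\oplus_yB$. This measure is symmetric in $A,B$, and its total mass is
\[
K(A,B):=(D(A)+D(B))\,\Capa E(A,B).
\]
A \emph{test function} is a continuous function $g$ on $\T\times\cS$ that has continuous $x$-derivatives up to order two and vanishes for large masses. We set
\[
\Gamma g(x;A,B):=\int_\cS\big[g(x,A')-g(x,A)-g(x,B)\big]\,\Gamma(A,B;dA').
\]

\begin{defn}\label{solution}
A solution is a continuous path $\mu_t=f_t(x,dA)\,dx$ in $\cM$ with the following properties. The mass $\la m,\mu_t\ra$ equals $1$ for all $t$. For every $L$, the function $f_t(x,\cS_{\le L})$ is bounded on bounded time intervals. For every test function $g$,
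\begin{equation}\label{kinetic}
\la g,\mu_t\ra=\int_\T g(x,\{0\})\rho_0\,dx+\int_0^t\la D\Delta g,\mu_s\ra\,ds
+\frac12\int_0^t\!\!\int_\T\!\iint\Gamma g(x;A,B)\,f_s(x,dA)f_s(x,dB)\,dx\,ds.
\end{equation}
\end{defn}

Our first theorem needs no further assumption.

\begin{theorem}\label{main1}
In both models, the laws of $\mu^N$ are tight in the Skorokhod space of $\cM$-valued paths on $[0,\infty)$, and every limit law is concentrated on solutions of \eqref{kinetic}. Moreover, for all $N\ge1$, $t\ge0$ and $L\ge4$,
\begin{equation}\label{tail}
\E\la m\one_{m>L},\mu^N_t\ra\le C\|\rho_0\|_\infty e^{2t}\times
\begin{cases}L^{\chi-1}&\textrm{in (S)},\\ (\ln L)^{-1}&\textrm{in (R)}.\end{cases}
\end{equation}
\end{theorem}

The second theorem gives convergence of the whole sequence.

\begin{theorem}\label{main2}
Let $T>0$ and assume one of the following conditions:
\begin{enumerate}
\item[(a)] $\rho_0\equiv1$;
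\item[(b)] $D(A)=D_1m(A)^{-\gamma}$, where either $\gamma=0$, or $\gamma>0$ and $\chi+\gamma/2<1$;
\item[(c)] $T\le c/\|\rho_0\|_\infty$, where $c>0$ depends only on the model.
\end{enumerate}
Then \eqref{kinetic} has exactly one solution $\mu$ on $[0,T]$. For every continuous $g$ with $|g|\le Cm$,
\begin{equation}\label{conv}
\sup_{0\le t\le T}|\la g,\mu^N_t-\mu_t\ra|\to0\quad\textrm{ in probability as }N\to\infty.
\end{equation}
\end{theorem}

In (S) we have $\Capa E(A,B)=4\pi(r_m+r_n)$. Hence, if $D$ depends only on the mass, the functions $f_m:=f_t(x,\cS_m)$ solve \eqref{smol}. The choice $\chi=\gamma=1/3$ in (b) gives the following statement.

\begin{cor}\label{cor}
Consider fusing spheres with $r_m=r_1m^{1/3}$ and $D_m=D_1m^{-1/3}$. For every bounded $\rho_0$ and every $m$, the empirical measure of the centres of the spheres of mass $m$, normalized by $N$, converges weakly to $f_m(x,t)\,dx$. The convergence holds in probability, uniformly on bounded time intervals, and $(f_m)$ is a global mass-conserving solution of \eqref{smol}.
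\end{cor}

We add some comments on these statements.
\begin{enumerate}
\item For rigid aggregates, \eqref{kinetic} is an equation on the space of shapes. It determines the geometry of the aggregates as well as their masses. No fractal dimension or collision radius is postulated.

\item Condition (a) is the usual setting of cluster aggregation in a periodic box. It allows every bounded continuous diffusivity, such as a negative power of the mass or the inverse of $\Capa E(A)$.

\item The range $\chi<1$ in (S) is optimal up to the endpoint. If $r_m=m^\chi$ with $\chi>1$ and $D$ is constant, the spatially homogeneous system \eqref{smol} has no solution on any time interval \cite{CdC}. Rigid aggregates sit at the endpoint, since their diameter can be proportional to their mass. They are handled by the logarithm in \eqref{tail}.

\item For rigid aggregates with nonconstant $D$ and nonuniform $\rho_0$, Theorem \ref{main1} is global in time, but we prove uniqueness only for short times. We obtain no rate in \eqref{conv}. Rotations and hydrodynamic interactions are not part of the models.
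\end{enumerate}

The first rigorous result on Smoluchowski's model is due to Lang and Nguyen \cite{LN}. In their work the radius and the diffusivity do not depend on the mass. Sznitman \cite{Szn} treated annihilating spheres. Mass-dependent diffusivities were reached by Hammond and Rezakhanlou \cite{HR1}, mass-dependent ranges by Rezakhanlou \cite{Rez}, and continuous masses in \cite{YRH}; see also the survey \cite{Ham}. These three works use a soft interaction, in which two nearby particles merge at a finite rate.

For merging on contact with Einstein's law, Norris \cite{Nor04} announced a derivation and gave it in outline, and he studied the limit equation in \cite{Nor14}. A statement of the type of Corollary \ref{cor} therefore goes back to him, but we know of no complete published proof. Coagulation equations on general spaces of clusters were studied in \cite{Nor00} for prescribed rates. We know of no earlier derivation of a kinetic equation from the dynamics (R), even for short times.

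Our starting point is the work of Sini and Wang \cite{SW} on the heat equation outside many small fixed cavities. They compare heat potentials with Laplace potentials, and find that each cavity acts as a point source weighted by its capacitance. As a result, about $1/\eps$ cavities of size $\eps$ behave as an absorbing medium. The role of capacitance in such limits goes back to \cite{Spi,Kac,RT}. Here the cavity is $\eps E(A,B)$, and the absorbing medium is made of the diffusing clusters themselves. The cavities move, grow and are correlated, so two more ingredients are needed.

The first bounds the correlations of clusters of bounded mass by comparison with isolated subsystems. A related decomposition is used for mean-field coagulation in \cite{AKLP}. The second concerns large clusters. The Coulomb energy of the $N$ monomers is, up to a factor, a supermartingale, while a large cluster has a large energy per monomer. Newtonian potentials serve as Lyapunov functions in \cite{HR1}, but we have not seen them used in this way. The study of the limit equation adapts arguments from \cite{Nor00,HR2,Nor14}.

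Section \ref{prelim} collects facts on shapes and subsystems. Section \ref{two} analyses the encounter of two clusters. Theorem \ref{main1} is proved in Section \ref{many}, and Theorem \ref{main2} in Section \ref{unique}.

\section{Preliminaries}\label{prelim}
\setcounter{equation}{0}

We fix a time horizon $T$. The constant implied by $\lesssim$ may depend on the model, on $\|\rho_0\|_\infty$, on $T$ and on the test function at hand. The constants implied by $\lesssim_L$, and those denoted by $C_L$, may also depend on a mass cut-off $L$. None of them depends on $N$ or on the time step $h$. Estimates involving $C_L$ or $\lesssim_L$ are stated for $N$ large in terms of $L$. The letters $m,n$ stand for the masses of $A,B$.

We use two classical facts \cite{PS}. Let $Z$ be the Brownian motion in $\R^3$ with generator $\Delta$, and let $\tau_E$ be its hitting time of $E$. First,
\begin{equation}\label{erfc}
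\PP_x(\tau_{\B(0,\rho)}\le t)=\frac{\rho}{|x|}\,\mathrm{erfc}\Big(\frac{|x|-\rho}{2\sqrt t}\Big),\qquad |x|>\rho.
\end{equation}
Second, let $E$ be a finite union of closed balls and let $\psi$ be a bounded Borel function on $E$. Then $v(x):=\E_x[\psi(Z_{\tau_E});\tau_E<\infty]$ is harmonic outside $E$, and
\begin{equation}\label{far}
\lim_{|x|\to\infty}4\pi|x|\,v(x)=\la\psi,e_E\ra.
\end{equation}

\begin{lemma}\label{geometry}
Each $\cS_m$ is compact, and $E(A,B)\subset\B(0,C(m+n)^\chi)$. In particular,
\begin{equation}\label{Kbound}
K(A,B)\lesssim(D(A)+D(B))(m+n)^\chi\lesssim m+n.
\end{equation}
For every test function $g$, the function $\Gamma g$ is continuous.
\end{lemma}

{\bf Proof.} Compactness follows by induction on $m$. The inclusion is clear in (S). In (R), induction shows that the points of $A\in\cS_m$ form a connected graph when points at distance at most $2r_1$ are joined. Hence $|a_i|\le2r_1m$, which gives the inclusion.

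For fixed masses, $E=E(A,B)$ is a union of a fixed number of balls of one fixed radius, whose centres depend continuously on $(A,B)$. Let $E_{\pm\delta}$ be obtained by changing this radius by $\pm\delta$. For $(A',B')$ close to $(A,B)$, the set $E':=E(A',B')$ lies between $E_{-\delta}$ and $E_\delta$. As $\delta\to0$, $\Capa E_\delta$ decreases to $\Capa E$, and $\Capa E_{-\delta}$ increases to the capacitance of the union of the open balls. The latter equals $\Capa E$, because a Brownian path that hits a closed ball enters its interior immediately.

For $F\subset F'$, the equilibrium potentials satisfy $\|\nabla(u_{F'}-u_F)\|_{L^2}^2=\Capa F'-\Capa F$. Thus $\nabla u_{E'}\to\nabla u_E$ in $L^2$ as $(A',B')\to(A,B)$. The measures $e_{E'}=-\Delta u_{E'}$ have bounded masses and supports, so they converge weakly to $e_E$. Extending $g$ continuously to all shapes, we obtain the continuity of $\Gamma g$. \hfill $\Box$

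\medskip
Define the energy per monomer of a shape by
\[
\mathcal E(A):=\frac1m\sum_{i\ne j}\frac{e^{-|a_i-a_j|/m}}{|a_i-a_j|}\in[0,\infty].
\]

\begin{lemma}\label{energy}
For $A\in\cS_m$ with $m\ge4$, we have $\mathcal E(A)\ge c\,m^{1-\chi}$ in (S) and $\mathcal E(A)\ge c\ln m$ in (R). The constant $c>0$ depends only on the model.
\end{lemma}

{\bf Proof.} In (R), fix $i$ and list the other points by exploring the connected graph from $a_i$. The $k$-th point is within distance $2r_1k$ of $a_i$. The sum over $j$ is therefore at least $e^{-2r_1}\sum_{k<m}(2r_1k)^{-1}$.

In (S), let $I(A):=\sum_i|a_i|^2$. For $n\le m$ and $y\in E(A,B)$,
\[
I(A\oplus_yB)=I(A)+I(B)+\frac{mn}{m+n}|y|^2\le I(A)+I(B)+Cnm^{2\chi}.
\]
Also, $(m+n)^{1+2\chi}-m^{1+2\chi}-n^{1+2\chi}\ge2\chi nm^{2\chi}$. By induction, $I(A)\le C'm^{1+2\chi}$ on $\cS_m$. Hence at least $m/2$ of the points lie within distance $\sqrt{2C'}\,m^\chi$ of the origin. They form at least $m^2/8$ ordered pairs, which gives the claim. \hfill $\Box$

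\medskip
Given a subset $S$ of the initial clusters, the \emph{subsystem} $S$ is the process obtained by deleting all the others and keeping the same $\eps$, labels and Brownian motions. We use the same notion for the process restarted at a later time. A \emph{stage} is any configuration the process passes through, including those between simultaneous mergers.

\begin{lemma}\label{restriction}
Suppose that at some stage $S$ is exactly the set of constituents of one cluster. Then the subsystem $S$ has merged into a single cluster by that time, and this cluster has the same position and shape.
\end{lemma}

{\bf Proof.} Clusters never split, so no earlier merger has joined a part of $S$ to anything outside $S$. Between mergers, the clusters made from $S$ move as they do in the subsystem. Time advances only when there is no contact. When the full process merges two clusters made from $S$, that pair has priority over all pairs in contact, hence over those made from $S$. The subsystem therefore performs the same mergers in the same order. \hfill $\Box$

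\section{Proof of Theorem \ref{main1}: the case of two clusters}\label{two}
\setcounter{equation}{0}

The relative position of two free clusters is a Brownian motion with generator $\kappa\Delta$, where $\kappa=D(A)+D(B)$. They meet when it reaches the cavity $\eps E(A,B)$. The next result is a version of the single cavity expansion of \cite{SW}. It is stated in $L^1$, is uniform in the shape, and records the point of contact. We write $p_t$ for the kernel of $e^{t\Delta}$ on $\T$.

\begin{prop}\label{single}
Let $E\subset\B(0,R)$ be a finite union of closed balls, with $\eps R<1/4$. Let $\psi$ be a Borel function on $E$ with $|\psi|\le1$, and let $0<\kappa\le2$ and $0<h\le T$. Consider the Brownian motion on $\T$ with generator $\kappa\Delta$. Let $\tau$ be its hitting time of $\eps E$, and let $\eps Y$, with $Y\in E$, be the point it hits. Then
\begin{equation}\label{expansion}
\int_\T\Big|\E_x[\psi(Y);\tau\le h]-\eps\kappa\la\psi,e_E\ra\int_0^hp_{\kappa u}(x)\,du\Big|\,dx\le C\eps^2,
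\end{equation}
where $C$ depends only on $R$ and $T$. In particular,
\begin{equation}\label{hit}
\int_\T\PP_x(\tau\le h)\,dx\le C\eps(h+\eps).
\end{equation}
\end{prop}

{\bf Proof.} After a time change, we may take $\kappa=1$ and replace $h$ by $t:=\kappa h\le2T$. Constants in this proof depend on $R$ and $T$.

We first prove \eqref{expansion} in $\R^3$, with the Gaussian kernel $\bar p_u$ in place of $p_u$. Let $v(x):=\E_x[\psi(Y);\tau<\infty]$, so that $|v(x)|\le\min(1,\eps R/|x|)$. The Markov property at time $t$ gives
\begin{equation}\label{markov}
\E_x[\psi(Y);\tau\le t]=(v-\bar p_t*v)(x)+\E_x[v(Z_t);\tau\le t].
\end{equation}
By time reversal and \eqref{erfc}, the $L^1$ norm of the last term is at most
\[
\int_{\R^3}|v(y)|\,\PP_y(\tau\le t)\,dy\le C\eps^2.
\]

Next we replace $v$ by a Laplace potential. Let $\vartheta$ be a smooth cut-off at scale $\eps R$ that vanishes on $\B(0,2\eps R)$ and equals $1$ outside $\B(0,3\eps R)$. Put $\tilde v:=\vartheta v$ and $\sigma:=-\Delta\tilde v$. Then $\|v-\tilde v\|_{L^1}\le C\eps^3$, and $\sigma$ is supported in $\B(0,3\eps R)$. Interior estimates for harmonic functions give $\|\sigma\|_{L^1}\le C\eps$. Since $\tilde v$ vanishes at infinity, it is the Newtonian potential of $\sigma$. By \eqref{far} and scaling, $\int\sigma=\eps\la\psi,e_E\ra$. Now $\tilde v-\bar p_t*\tilde v=\int_0^t\bar p_u*\sigma\,du$, and
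\[
\int_0^t\Big\|\bar p_u*\sigma-\bar p_u\int\sigma\Big\|_{L^1}du\le3\eps R\,\|\sigma\|_{L^1}\int_0^t\|\nabla\bar p_u\|_{L^1}\,du\le C\eps^2.
\]
Together with \eqref{markov}, this proves the estimate in $\R^3$.

To pass to $\T$, lift the path and let $\tau_k$ be the hitting time of $k+\eps E$, for $k\in\mathbb Z^3$. The variable $\psi(Y)\one_{\tau\le t}$ differs from the sum over $k$ of the corresponding variables for the separate copies by at most $\#\{(k,l):\tau_k<\tau_l\le t\}$. The expectation of this number, integrated over a unit cell, equals
\[
\sum_{l\ne0}\int_{\R^3}\PP_x(\tau_0<\tau_l\le t)\,dx\le C\eps^2,
\]
by the strong Markov property and \eqref{erfc}. Periodizing the estimate in $\R^3$ gives \eqref{expansion}. The choice $\psi=1$ gives \eqref{hit}. \hfill $\Box$

\section{Proof of Theorem \ref{main1}: the case of many clusters}\label{many}
\setcounter{equation}{0}

Given $L\ge4$, we call a cluster \emph{light} if its mass is at most $L$, and \emph{heavy} otherwise.

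\subsection{A priori estimate of the heavy clusters}

We first prove \eqref{tail}. Each label $i$ carries one point $a_i$ of the shape of its cluster $(x,A)$. Set $X_i(t):=x+\eps a_i\in\T$. In (R) this is the centre of the $i$-th ball, while in (S) it is only an auxiliary point. By the definition of $\oplus_y$, the path $X_i$ \emph{does not jump at mergers}.

Hence, for $i\ne j$, the lift of $X_i-X_j$ is a continuous martingale with covariation $2\kappa_{ij}(t)\,\mathrm{Id}\,dt$. Here $\kappa_{ij}$ is the sum of the two diffusivities if $i$ and $j$ are in different clusters, and $\kappa_{ij}=0$ otherwise. In particular, $0\le\kappa_{ij}\le2$. Let
\[
G(x):=\sum_{k\in\mathbb Z^3}\frac{e^{-|x+k|}}{|x+k|}.
\]
Then $\Delta G=G$ on $\T\setminus\{0\}$ and $\int_\T G=4\pi$. By It\^o's formula, $e^{-2t}G(X_i-X_j)$ is a nonnegative local supermartingale up to the time when $X_i=X_j$. That time is therefore infinite, and
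\[
\E\,G(X_i(t)-X_j(t))\le e^{2t}\,\E\,G(X_i(0)-X_j(0))\le4\pi\|\rho_0\|_\infty e^{2t}.
\]

A cluster of shape $A$ has mass $m\le N$, so $\eps\le1/m$. The pairs of labels inside it thus satisfy
\[
\sum_{i\ne j}G(X_i-X_j)\ge\sum_{i\ne j}\frac{e^{-\eps|a_i-a_j|}}{\eps|a_i-a_j|}\ge Nm\,\mathcal E(A).
\]
Summing over the clusters, we find $\E\la m\,\mathcal E,\mu^N_t\ra\le4\pi\|\rho_0\|_\infty e^{2t}$. Lemma \ref{energy} now gives \eqref{tail}.

We denote by $\eta_L$ the right-hand side of \eqref{tail} at $t=T$, so that $\eta_L\to0$ as $L\to\infty$. Note also that $\la m\one_{m>L},\mu^N_t\ra$ is nondecreasing in $t$.

\subsection{A priori estimate of the correlations}

\begin{lemma}\label{tree}
Start the process from $k$ clusters with given shapes of total mass at most $L$, at independent uniform positions. For $h\le T$, the probability that they merge into one cluster by time $h$ is at most $C_L[\eps(h+\eps)]^{k-1}$.
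\end{lemma}

{\bf Proof.} We argue by induction on $k$, the case $k=1$ being trivial. The last merger joins two clusters, made from complementary nonempty sets $S$ and $S'$. There are at most $2^L$ choices of $S$, so we fix one. The subsystems $S$ and $S'$ are independent. Let $\theta$ be the first time at which each of them is a single cluster. By Lemma \ref{restriction}, our event implies that $\theta\le h$ and that these two clusters are in contact at some time in $[\theta,h]$.

The induction hypothesis gives $\PP(\theta\le h)\lesssim_L[\eps(h+\eps)]^{k-2}$. A common translation of the initial positions in $S$ preserves the joint law, and it changes neither $\theta$ nor the two shapes. Given $\theta$ and the shapes, the relative position at time $\theta$ is therefore uniform on $\T$. By the strong Markov property and \eqref{hit}, the conditional probability of a contact is $\lesssim_L\eps(h+\eps)$. \hfill $\Box$

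\begin{lemma}\label{correlation}
For each $t\le T$, there is a measure $\lambda^N_t$ on $\cS_{\le L}$, of total mass at most $C_L$, with the following property. For all $k\ge1$ and all measurable $F\ge0$,
\begin{equation}\label{corr}
\E\sum_{\alpha_1,\dots,\alpha_k}F(z_{\alpha_1},\dots,z_{\alpha_k})\le N^k\int F\,d(dx\otimes\lambda^N_t)^{\otimes k}.
\end{equation}
The sum runs over the $k$-tuples of distinct light clusters at time $t$, and $z_\alpha=(x_\alpha,A_\alpha)$ is the state of the cluster $\alpha$.
\end{lemma}

{\bf Proof.} For a set $S$ of labels, let $\Omega_S$ be the event that the subsystem $S$ is a single cluster at time $t$, and let $z_S$ be the state of that cluster. By Lemma \ref{restriction}, the sum in \eqref{corr} is at most
\[
\sum_{S_1,\dots,S_k}F(z_{S_1},\dots,z_{S_k})\prod_{i=1}^k\one_{\Omega_{S_i}},
\]
where the $S_i$ are disjoint sets of at most $L$ labels. The corresponding subsystems are independent.

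There are at most $N^m$ sets $S$ of size $m$. The law of each such subsystem is at most $\|\rho_0\|_\infty^m$ times the law of $m$ monomers started from uniform positions. Under the latter law, translation invariance shows that $z_S$, restricted to $\Omega_S$, has a distribution of the form $dx\otimes\pi_m$. Lemma \ref{tree} gives $\pi_m(\cS_m)\lesssim_L\eps^{m-1}$. Since $N\eps=1$, the measure $\lambda^N_t:=\sum_{m\le L}N^{m-1}\|\rho_0\|_\infty^m\pi_m$ has the required properties. \hfill $\Box$

\subsection{The mergers in a short time interval}

Fix an interval $(s,s+h]\subset[0,T]$ with $\eps\le h\le1$, and let $\cF_s$ be the history up to time $s$. In this subsection, $\alpha,\beta,\gamma$ denote light clusters present at time $s$.

The \emph{free copy} of $\alpha$ keeps the shape $A_\alpha$, follows the Brownian motion that drives $\alpha$ at time $s$, and ignores all contacts. Given $\cF_s$, the free copies are independent. Let $\tau_{\alpha\beta}$ be the first time after $s$ at which the free copies of $\alpha$ and $\beta$ are in contact. We call the pair \emph{linked}, and write $\alpha\sim\beta$, if $\tau_{\alpha\beta}\le s+h$. Set
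\[
d_\alpha:=\#\{\beta\ne\alpha:\alpha\sim\beta\},\qquad P_s:=\frac12\sum_\alpha d_\alpha .
\]

A linked pair is \emph{realized} if, in the true process, $\alpha$ and $\beta$ merge with each other before either takes part in another merger. This then happens at time $\tau_{\alpha\beta}$, in the configuration of the free copies. A merger in $(s,s+h]$ is \emph{irregular} if at least one of its two participants is light and it is not the merger of a realized pair. Let $I_s$ be the number of irregular mergers and $U_s$ the number of linked pairs that are not realized. Let $H_s$ be the number of labels that are in a light cluster at time $s$ and in a heavy cluster at time $s+h$.

\begin{lemma}\label{count}
We have
\begin{gather}
\E\sum_\alpha d_\alpha\lesssim_LNh,\qquad \E\sum_\alpha d_\alpha(d_\alpha-1)\lesssim_LNh^2,\qquad \E P_s^2\lesssim_LN^2h^2+N,\label{degrees}\\
\E(I_s+U_s)\le C_LNh^2+3\,\E H_s.\label{irregular}
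\end{gather}
\end{lemma}

{\bf Proof.} We condition on $\cF_s$ and use \eqref{corr}. This reduces the count of any type of $k$-tuple to a probability for $k$ clusters with fixed light shapes and independent uniform positions, multiplied by $C_LN^k$.

By \eqref{hit}, two such clusters are linked with probability $\lesssim_L\eps h$. This gives the first bound. For the second, consider the event $\tau_{\alpha\beta}\le\tau_{\alpha\gamma}\le s+h$. At time $\tau_{\alpha\beta}$, the position of the copy of $\gamma$ is uniform and independent of the other two copies. The strong Markov property and \eqref{hit} show that the event has probability $\lesssim_L(\eps h)^2$, which gives the second bound. Finally, $P_s^2$ is at most $\sum_\alpha d_\alpha^2$ plus the number of ordered couples of disjoint linked pairs. The expectation of the latter is $\lesssim_LN^4(\eps h)^2$. This proves \eqref{degrees}.

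An irregular merger with a heavy result moves at least one label from a light cluster to a heavy one. There are at most $H_s$ such mergers. If the result is light, it is made of $k$ clusters present at time $s$, with $3\le k\le L$, since $k=2$ would give a realized pair. By Lemma \ref{restriction}, these $k$ clusters also merge into one when they evolve alone from time $s$. By Lemmas \ref{tree} and \ref{correlation}, the expected number of such sets is $\lesssim_L\sum_{k=3}^LN^k(\eps h)^{k-1}\lesssim_LNh^2$. Hence $\E I_s\le C_LNh^2+\E H_s$.

Now let $\{\alpha,\beta\}$ be linked but not realized. Consider the first merger after time $s$ that involves one of the two, say $\alpha$. It occurs no later than $\tau_{\alpha\beta}$. Either it is the merger of a realized pair $\{\alpha,\gamma\}$ with $\gamma\ne\beta$, so that $d_\alpha\ge2$, or it is irregular. Thus the pair has a member with $d_\alpha\ge2$, or a member with $d_\alpha=1$ whose first merger is irregular. It follows that $U_s\le\sum_\alpha d_\alpha(d_\alpha-1)+2I_s$, and \eqref{irregular} is proved. \hfill $\Box$

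\medskip
Let $g$ be a test function that vanishes for masses larger than $M$, and let $L\ge M$. Let $J^N(s,t)$ be the sum of the jumps of $\la g,\mu^N\ra$ in $(s,t]$. Only mergers with a light participant contribute to it, each by at most $3\|g\|_\infty/N$. Define
\[
k^h_{A,B}(x):=\frac1h\int_{h^2}^hp_{(D(A)+D(B))u}(x)\,du
\]
and
\[
Q_{L,h}(\mu):=\frac12\iint_{(\T\times\cS_{\le L})^2}k^h_{A,B}(x'-x)\,\Gamma g(x;A,B)\,\mu(dx,dA)\,\mu(dx',dB).
\]
The diffusivity is bounded below on the compact set $\cS_{\le L}$. By Lemma \ref{geometry}, $Q_{L,h}$ is therefore a bounded continuous function on $\cM$.

\begin{prop}\label{step}
There is a constant $C$ independent of $L$ such that
\[
\E\big|J^N(s,s+h)-h\,Q_{L,h}(\mu^N_s)\big|\le C_Lh^{5/4}+\frac CN\,\E H_s+C_{L,h}N^{-1/2}.
\]
\end{prop}

{\bf Proof.} If $\alpha\sim\beta$, let $\xi_{\alpha\beta}$ be the change in the sum of the values of $g$ that merging the two free copies at time $\tau_{\alpha\beta}$ would produce. Otherwise let $\xi_{\alpha\beta}:=0$. Realized pairs contribute equally to $J^N$ and to the sum below, so
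\begin{equation}\label{s1}
\Big|J^N(s,s+h)-\frac1{2N}\sum_{\alpha\ne\beta}\xi_{\alpha\beta}\Big|\le\frac{3\|g\|_\infty}N(I_s+U_s).
\end{equation}

Next we freeze the space variable. Let $\eps Y_{\alpha\beta}$ be the position of the copy of $\beta$ relative to that of $\alpha$ at time $\tau_{\alpha\beta}$. With $x_\alpha$ the position at time $s$, set
\[
\psi_{\alpha\beta}(y):=g(x_\alpha,A_\alpha\oplus_yA_\beta)-g(x_\alpha,A_\alpha)-g(x_\alpha,A_\beta),\qquad
\zeta_{\alpha\beta}:=\psi_{\alpha\beta}(Y_{\alpha\beta})\one_{\alpha\sim\beta}.
\]
Let $\omega_\alpha$ be the indicator of the event that the copy of $\alpha$ moves farther than $h^{1/4}$ from $x_\alpha$ during the interval. The eighth moment of the maximal displacement is $\lesssim h^4$, so $\E[\omega_\alpha|\cF_s]\lesssim h^2$. Since $g$ is Lipschitz in $x$ and $\eps\le h$, we have $|\xi_{\alpha\beta}-\zeta_{\alpha\beta}|\lesssim_L(h^{1/4}+\omega_\alpha)\one_{\alpha\sim\beta}$. Using $d_\alpha\omega_\alpha\le\omega_\alpha+d_\alpha(d_\alpha-1)$ and \eqref{degrees}, we get
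\begin{equation}\label{s2}
\frac1N\,\E\sum_{\alpha\ne\beta}|\xi_{\alpha\beta}-\zeta_{\alpha\beta}|\lesssim_Lh^{5/4}.
\end{equation}

Given $\cF_s$, two variables $\zeta_{\alpha\beta}$ with disjoint sets of indices are independent. The remaining covariances add up to at most $C\sum_\alpha\big(\E[d_\alpha^2|\cF_s]+\E[d_\alpha|\cF_s]^2\big)$. By \eqref{degrees}, the expectation of this quantity is $\lesssim_LN$. Therefore
\begin{equation}\label{s3}
\frac1N\,\E\Big|\sum_{\alpha\ne\beta}\big(\zeta_{\alpha\beta}-\E[\zeta_{\alpha\beta}|\cF_s]\big)\Big|\lesssim_LN^{-1/2}.
\end{equation}

We now apply Proposition \ref{single} with $E=E(A_\alpha,A_\beta)$ and $\kappa=D(A_\alpha)+D(A_\beta)$. Note that $\kappa\la\psi_{\alpha\beta},e_E\ra=\Gamma g(x_\alpha;A_\alpha,A_\beta)$. Moving the times $u<h^2$ in \eqref{expansion} into the remainder, we obtain
\[
\E[\zeta_{\alpha\beta}|\cF_s]=\eps h\,k^h_{A_\alpha,A_\beta}(x_\beta-x_\alpha)\,\Gamma g(x_\alpha;A_\alpha,A_\beta)+\mathcal R(z_\alpha,z_\beta),
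\]
where $\int_\T|\mathcal R(z,(x',B))|\,dx'\lesssim_L\eps^2+\eps h^2$, uniformly in $z$ and $B$. By \eqref{corr}, the remainders contribute $\lesssim_L\eps+h^2$ to the normalized sum, in expectation. The main terms, summed and divided by $2N$, give $hQ_{L,h}(\mu^N_s)$, except for the diagonal $\alpha=\beta$. The diagonal contributes at most $C_{L,h}/N$. Combining this with \eqref{irregular} and \eqref{s1}--\eqref{s3} completes the proof. \hfill $\Box$

\subsection{End of the proof of Theorem \ref{main1}}

For a path $\mu$ in $\cM$, let
\[
\Lambda_t(\mu):=\la g,\mu_t-\mu_0\ra-\int_0^t\la D\Delta g,\mu_s\ra\,ds.
\]
It\^o's formula gives
\begin{equation}\label{ito}
\Lambda_t(\mu^N)=J^N(0,t)+\mathcal N^N_t,\qquad \E\sup_{t\le T}|\mathcal N^N_t|^2\lesssim N^{-1},
\end{equation}
where $\mathcal N^N$ is a martingale. The probability of a contact at time zero is $\lesssim N^2\eps^3\to0$. Hence $\mu^N_0\to\rho_0\,dx\otimes\delta_{\{0\}}$ in probability.

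\medskip
\emph{Tightness.} Divide $[0,T]$ into intervals of length $h$ with left endpoints $s_j$. On the $j$-th interval, the oscillation of $J^N(0,\cdot)$ is $\lesssim(P_{s_j}+I_{s_j})/N$. Also, $\sum_jH_{s_j}\le N\la m\one_{m>L},\mu^N_T\ra$. By Lemma \ref{count},
\[
\limsup_{N\to\infty}\frac1N\,\E\max_j(P_{s_j}+I_{s_j})
\le\limsup_{N\to\infty}\frac1N\Big[\Big(\sum_j\E P_{s_j}^2\Big)^{1/2}+\sum_j\E I_{s_j}\Big]\le C_Lh^{1/2}+3\eta_L.
\]
This is as small as we wish if we choose first $L$ and then $h$. Together with \eqref{ito}, it controls the modulus of continuity of $\la g,\mu^N_t\ra$. The space $\cM$ is compact, its topology is defined by countably many test functions, and $T$ is arbitrary. Thus the laws of $\mu^N$ are tight, and every limit in law $\mu$ has continuous paths. We fix such a limit and the corresponding subsequence.

\medskip
\emph{Mass and density bounds.} For $t\le T$ we have $0\le1-\la m\one_{m\le L},\mu^N_t\ra\le\la m\one_{m>L},\mu^N_T\ra$. Passing to the limit, we see that $1-\la m\one_{m\le L},\mu_t\ra$ is nonnegative, and that its supremum over $t\le T$ has expectation at most $\eta_L$. Hence, almost surely, $\la m,\mu_t\ra=1$ for all $t$.

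Fix $t\le T$. Along a further subsequence, $\lambda^N_t$ converges weakly to some $\lambda'$. Let $\phi\ge0$ be continuous and supported in $\T\times\cS_{\le L}$. In the expansion of $\la\phi,\mu^N_t\ra^k$, the terms with a repeated cluster add up to $O(1/N)$. So \eqref{corr} gives $\E\la\phi,\mu_t\ra^k\le\la\phi,dx\otimes\lambda'\ra^k$ for all $k$. Letting $k\to\infty$ and using a countable dense set of functions $\phi$, we find that, almost surely,
\begin{equation}\label{domination}
\mu_t\le dx\otimes\lambda'\ \textrm{ on }\T\times\cS_{\le L},\ \textrm{ for some measure }\lambda'\textrm{ of total mass at most }C_L.
\end{equation}
Property \eqref{domination} defines a closed subset of $\cM$. By continuity of the paths, it holds almost surely for all $t\le T$ at once. In particular, $\mu_t=f_t(x,dA)\,dx$ with $f_t(x,\cS_{\le L})\le C_L$.

\medskip
\emph{The equation.} Let $t+h\le T$. A given label is counted in $H_s$ only for $s$ in a set of length at most $h$. Hence $h^{-1}\int_0^t\E H_s\,ds\le N\eta_L$. We integrate the estimate of Proposition \ref{step} over $s\in(0,t)$, divide by $h$, use \eqref{ito}, and let $N\to\infty$. This gives
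\begin{equation}\label{almost}
\E\Big|\frac1h\int_0^t\big(\Lambda_{s+h}(\mu)-\Lambda_s(\mu)\big)\,ds-\int_0^tQ_{L,h}(\mu_s)\,ds\Big|\le C_Lh^{1/4}+C\eta_L.
\end{equation}
As $h\to0$, the first term on the left tends to $\Lambda_t(\mu)$, by continuity. For the second, \eqref{domination} allows us to write $\mu_s=w(x,A)\,dx\,\lambda'(dA)$ on the light shapes, with $0\le w\le1$. For each $(A,B)$, the kernels $k^h_{A,B}$ form an approximate identity. By dominated convergence,
\[
Q_{L,h}(\mu_s)\to Q_L(\mu_s):=\frac12\int_\T\iint_{\cS_{\le L}^2}\Gamma g(x;A,B)\,f_s(x,dA)f_s(x,dB)\,dx,
\]
and $|Q_{L,h}(\mu_s)|\le C_L$. Thus \eqref{almost} yields $\E|\Lambda_t(\mu)-\int_0^tQ_L(\mu_s)\,ds|\le C\eta_L$.

Finally, \eqref{Kbound} gives $|\Gamma g|\lesssim(m+n)\one_{\min(m,n)\le M}$. The integral of this bound against $f_s(x,dA)f_s(x,dB)\,dx$ is $\lesssim_M\la m,\mu_s\ra=1$. We may therefore let $L\to\infty$, and we obtain \eqref{kinetic} almost surely for the given $g$ and $t$. Countable dense families of test functions and times complete the proof. \hfill $\Box$

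\section{Proof of Theorem \ref{main2}}\label{unique}
\setcounter{equation}{0}

We first rewrite \eqref{kinetic} as a family of scalar heat equations. Define a measure $\lambda$ on $\cS$ by taking $\lambda_1:=\delta_{\{0\}}$ on $\cS_1$ and
\[
\lambda_m:=\sum_{k+l=m}\iint\Gamma(A,B;\cdot)\,\lambda_k(dA)\lambda_l(dB)\quad\textrm{ on }\cS_m,\quad m\ge2.
\]
Each $\lambda_m$ is finite. For nonnegative functions $u,v$ on $\cS$, let $Q^+(u,v)$ be the density, with respect to $\lambda$, of
\[
\frac12\iint\Gamma(A,B;\cdot)\,u(A)v(B)\,\lambda(dA)\lambda(dB),
\]
and let $V[u](A):=\int K(A,B)u(B)\,\lambda(dB)$. The map $Q^+$ is symmetric, bilinear and monotone.

Let $\mu$ be a solution. By the usual approximation, \eqref{kinetic} extends to test functions that are $C^1$ in time. The choice $e^{(t-s)D(A)\Delta}g$ gives Duhamel's formula. Dropping the loss term in that formula and arguing by induction on $m$, we find that $\mu_t=f(t,x,A)\,dx\,\lambda(dA)$, with $f$ bounded on each $[0,T]\times\T\times\cS_m$. For $\lambda$-almost every $A$, the function $f(\cdot,\cdot,A)$ is then the mild solution of
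\begin{equation}\label{scalar}
(\partial_t-D(A)\Delta)f=Q^+(f,f)-fV[f].
\end{equation}
The right-hand side is in $L^1((0,T)\times\T)$, by \eqref{Kbound} and the mass bound.

\begin{lemma}\label{weakstrong}
Suppose that a solution on $[0,T]$ satisfies
\begin{equation}\label{strong}
\sup_{t\le T}\Big\|\int_\cS m^2f(t,\cdot,A)\,\lambda(dA)\Big\|_{L^\infty(\T)}<\infty.
\end{equation}
Then it is the only solution on $[0,T]$.
\end{lemma}

{\bf Proof.} Let $\tilde f$ be another solution. Put $u:=(f-\tilde f)_+$, $v:=(\tilde f-f)_+$ and $w:=\min(f,\tilde f)$. Then
\[
Q^+(f,f)-Q^+(\tilde f,\tilde f)\le Q^+(f,f)-Q^+(w,w)\le2Q^+(u,f).
\]
On the set $\{f>\tilde f\}$, we also have $\tilde fV[\tilde f]-fV[f]\le fV[v]-uV[f]$. Kato's inequality for the heat equation with an $L^1$ source gives, for almost every $A$,
\[
\int_\T u(t)\,dx\le\int_0^t\!\!\int_\T\big(2Q^+(u,f)-uV[f]+fV[v]\big)\,dx\,ds.
\]
We multiply by $m\one_{m\le L}$ and integrate with respect to $\lambda$. We use $(m+n)\one_{m+n\le L}-m\one_{m\le L}\le n$, and then let $L\to\infty$. The quantity $y(t):=\int_\T\int_\cS m\,u(t)\,d\lambda\,dx$ then satisfies
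\[
y(t)\le\int_0^t\!\!\int_\T\iint K(A,B)\,n\,f(B)\,\big(u(A)+v(A)\big)\,\lambda(dA)\lambda(dB)\,dx\,ds.
\]
Both solutions have mass one, so $\int_\T\int_\cS m\,v\,d\lambda\,dx=y$. Since $K\lesssim mn$, condition \eqref{strong} gives $y(t)\le C\int_0^ty$. Hence $y=0$, and $u=v=0$. \hfill $\Box$

\medskip
It remains to find, in each case, one solution that satisfies \eqref{strong}.

\medskip
\emph{Case (a).} We look for a solution that does not depend on $x$. Replace $\Gamma$ by $\min(1,j/K)\,\Gamma$, with $j\in\mathbb N$. The equation becomes a locally Lipschitz differential equation in the Banach space of signed measures on $\cS$ with norm $\la m^2,|\cdot|\ra$. Its solution $\nu^j_t$, started from $\delta_{\{0\}}$, is nonnegative, as one sees by treating the loss term with an integrating factor. It has mass one, and \eqref{Kbound} gives
\[
\frac d{dt}\la m^2,\nu^j_t\ra\le\iint K\,mn\;d\nu^j_t\,d\nu^j_t\lesssim\la m^2,\nu^j_t\ra.
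\]
So $\nu^j$ is global, and its second moment is bounded on $[0,T]$ uniformly in $j$. On each compact set $\cS_m$, the paths $\nu^j$ are Lipschitz in time, uniformly in $j$. A subsequence therefore converges weakly on each $\cS_m$, uniformly in $t\le T$. Lemma \ref{geometry} and the second moment bound let us pass to the limit in the equation and in the mass. The limit $\nu_t$ yields a solution $dx\otimes\nu_t$ that satisfies \eqref{strong}.

\medskip
\emph{Case (b).} Solutions exist by Theorem \ref{main1}, and we show that each of them satisfies \eqref{strong}. We use a monotonicity property of the heat kernel that was exploited in \cite{HR2}. Write $f_m:=f_t(x,\cS_m)$ and $D_m:=D_1m^{-\gamma}$. For $p\ge1$, let
\[
Y_p(t):=\Big\|\sum_{m\le L}m^pD_m^{3/2}f_m(t)\Big\|_{L^\infty(\T)},
\]
which is bounded on $[0,T]$ for each $L$. Fix $t\le T$ and a smooth $\phi\ge0$ with $\int_\T\phi=1$. Set $\phi_m(s):=D_m^{3/2}e^{(t-s)D_m\Delta}\phi$. The function $D^{3/2}p_{Du}(x)$ is nondecreasing in $D$. Hence $\phi_m$ is nonincreasing in $m$, and $\int_\T\phi_m=D_m^{3/2}$.

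We insert $g=m^p\phi_m(s)\one_{m\le L}$ in the equation. For $n\le m$,
\[
\Gamma g\le K\,\big[(m+n)^p-m^p-n^p\big]\,\phi_m\,\one_{m+n\le L}.
\]
For $p=1$ the right-hand side vanishes, so $Y_1\le\|\rho_0\|_\infty$. Now take $p:=2+3\gamma/2$. The bracket is $\lesssim m^{p-1}n$, and \eqref{Kbound} gives $K\lesssim D_nm^\chi\lesssim D_n^{3/2}m^{\chi+\gamma/2}$. With $\delta:=1-\chi-\gamma/2\ge0$, the sum over $n$ is controlled by $Y_1$, and we obtain
\begin{equation}\label{moment}
\int_\T\phi\sum_{m\le L}m^pD_m^{3/2}f_m(t)\,dx\lesssim1+\int_0^t\sum_{m\le L}m^{p-\delta}\int_\T\phi_m(s)f_m(s)\,dx\,ds.
\end{equation}
If $\gamma=0$, then $\phi_m$ does not depend on $m$, and the last sum is $\lesssim Y_p(s)$. If $\gamma>0$, then $\delta>0$. On the block $2^j\le m<2^{j+1}$ we use $\phi_m\le\phi_{2^j}$ and $D_{2^j}\le2^\gamma D_m$. This block contributes $\lesssim2^{-j\delta}Y_p(s)$, so the sum is again $\lesssim Y_p(s)$.

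Taking the supremum over $\phi$ in \eqref{moment} gives $Y_p(t)\lesssim1+\int_0^tY_p$, with a constant independent of $L$. Gronwall's lemma and the limit $L\to\infty$ give \eqref{strong}.

\medskip
\emph{Case (c).} For any solution, let $F_m(t):=\int_{\cS_m}\|f(t,\cdot,A)\|_\infty\,\lambda(dA)$. Dropping the loss term in \eqref{scalar}, we get $F_1\le\|\rho_0\|_\infty$ and
\[
F_m(t)\le Cm\int_0^t\sum_{k+l=m}F_kF_l\,ds,\qquad m\ge2.
\]
Since $\sum_{k+l=m}(kl)^{-2}\le Cm^{-2}$, induction gives $F_m(t)\le\|\rho_0\|_\infty(bt)^{m-1}m^{-2}$. Here $b=C'\|\rho_0\|_\infty$, and $C'$ depends only on the model. Thus \eqref{strong} holds for $T\le1/(2b)$.

\medskip
In all three cases, Lemma \ref{weakstrong} shows that the solution on $[0,T]$ is unique. By Theorem \ref{main1}, $\mu^N$ converges in law to this deterministic continuous path, hence in probability and uniformly on $[0,T]$. This proves \eqref{conv} when $g$ vanishes for large masses. For a general $g$ with $|g|\le Cm$, the contribution of the masses larger than $L$ is small uniformly in $t\le T$, by \eqref{tail} for $\mu^N$ and by \eqref{strong} for $\mu$. This proves Theorem \ref{main2}, and with it Corollary \ref{cor}. \hfill $\Box$

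\end{document}
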